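\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Main Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cb}{\bar c}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\N}{\mathsf{N}}
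\newcommand{\V}{\mathbf{V}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}

\title[Scalar curvature on punctured spheres and caps]{Rigidity and flexibility of scalar curvature on punctured spheres and spherical caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture attributed to Gromov asserts that Llarull's theorem survives the removal of finitely many points from the round $n$-sphere, with no assumption on the metric near those points. It was known for a pair of antipodal points. We show that the conjecture is false in every dimension $n\geq3$, and we find the scale at which it fails: there are universal constants $c,C>0$ such that rigidity holds if the punctures are $C/n$-separated and fails if they are $c/n$-dense. Rigidity also holds for any finite subset of a closed hemisphere, and for any set of at most $\max\{n+1,e^{n/128}\}$ points. Finally, we prove that an open spherical cap is rigid exactly when it is larger than a hemisphere, and extremal exactly when it contains one. The rigidity statements come from a Dirac operator with potential, coupled where necessary to an auxiliary copy of itself.
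\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The round metric $g_0$ on $S^n$ cannot be enlarged without losing scalar curvature somewhere. This is the theorem of Llarull \cite{Llarull}: if $g\geq g_0$ and $R_g\geq n(n-1)$, then $g=g_0$. Gromov \cite{Gromov18,Gromov4} asked which closed sets $Z$ may be deleted from the sphere without affecting this conclusion. The question is difficult because a metric on $S^n\setminus Z$ may be incomplete, and nothing is known about the geometry of its ends. The basic case is that of a finite set. In the form recorded by Hirsch-Kazaras-Khuri-Zhang \cite{HKKZ}, who attribute it to \cite[Conjecture D]{Gromov18}, the conjecture is that every finite set may be deleted.

Earlier progress is of two kinds. The first concerns a pair of antipodal points, whose complement is a warped product. Gromov outlined an argument for this case in \cite{Gromov4}. In dimension $3$ it is the fourth Main Theorem of \cite{HKKZ}, and was also proved by Hu-Liu-Shi \cite{HLS}. B\"ar-Brendle-Hanke-Wang \cite{BBHW} and Wang-Xie \cite{WX1} then treated all dimensions. The second kind allows more general sets but restricts the metric. Complete metrics are discussed in \cite{Gromov18}, and metrics uniformly equivalent to $g_0$ are handled by Chu-Lee-Zhu \cite{CLZ}, Wang-Xie \cite{WX2}, and Wang-Wang-Xie \cite{WWX}. For unrestricted metrics the problem is listed as open in \cite{WX2}, and to our knowledge it was unresolved even for two points which are not antipodal.

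In this paper we disprove the conjecture, and we prove it for several large classes of punctures. The counterexamples are explicit and conformally flat. Each puncture is opened up into a hole, scalar curvature is gained on the thin walls between the holes, and the gain outweighs the cost of closing the holes again once the spacing is of order $1/n$. The rigidity theorems show that this order is the correct one.

The positive results use Dirac operators with a potential, as developed by Cecchini-Zeidler \cite{CZ}. We twist by the spinor bundle of a conformal metric $u^{-2}g_0$ and take a potential proportional to Clifford multiplication by $\nabla\log u$. When $u$ is the sine of the distance to a point, this is the construction of \cite{BBHW,WX1}. Related operators appear in the work of Chai-Wan \cite{CW} and, for more general conformal factors, Wang-Xie \cite{WX3}. Those two papers concern compact manifolds with a hypothesis on the boundary mean curvature. Here $u$ vanishes on the boundary of a domain, which removes the need for such a hypothesis. A small hole in that domain creates unwanted zero modes, and we cancel them against a second copy of the operator which lives only near the hole. The use of a second copy is in the spirit of relative index theory \cite{GL} and the long neck principle \cite{Cecchini}, but our coupling is designed to keep the estimate sharp.

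Throughout, $n\geq3$, manifolds and maps are smooth, and $S^n\subset\R^{n+1}$ is the unit sphere with coordinates $x_0,\dots,x_n$. Puncture sets are nonempty. Separation and density refer to the Euclidean distance $|x-y|$. A constant is \emph{universal} if it depends on nothing, not even $n$.

\section{Statement of Results}

The rigidity results hold for maps as well as for metrics, and we use the following terminology.

\begin{definition}
Let $\Omega\subset S^n$ be open and connected. A \emph{comparison triple} $(M,g,f)$ over $\Omega$ consists of a connected Riemannian spin $n$-manifold without boundary, not assumed complete, and a proper map $f:M\to\Omega$ of nonzero degree, such that $|df|\leq1$ and $R_g\geq n(n-1)$. We call $\Omega$ \emph{extremal} if $R_g\equiv n(n-1)$ for every comparison triple, and \emph{rigid} if $f$ is an isometry for every comparison triple.
\end{definition}

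Taking $f$ to be the identity, on a rigid domain the only metric with $g\geq g_0$ and $R_g\geq n(n-1)$ is $g_0$.

\subsection{Finitely many punctures}

Our first result is proved in Section \ref{S:counter}.

\begin{maintheorem}\label{T:counter}
There is a universal constant $c>0$ with the following property. If $Z\subset S^n$ is closed and every point of $S^n$ lies within distance $\delta$ of $Z$, then $S^n\setminus Z$ carries a smooth metric $g$ with
\[
g\geq g_0,\qquad R_g\geq c\,\delta^{-2}.
\]
In particular, in each dimension there are finite sets whose complements are not extremal.
\end{maintheorem}

Thus the conjecture fails, the general question \cite[Question 1.1]{WX2} has a negative answer already for finite sets, and the hypothesis of uniform equivalence in \cite{CLZ} cannot be dropped. The inequality $R_g>n(n-1)$ is reached when $\delta$ is a small multiple of $1/n$. The next theorem, proved in Section \ref{S:separated}, shows that this is optimal up to the constant.

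\begin{maintheorem}\label{T:separated}
There is a universal constant $C$ such that $S^n\setminus Z$ is rigid whenever distinct points of $Z$ are at distance at least $C/n$.
\end{maintheorem}

Main Theorem \ref{T:separated} has content only in high dimensions. The following result requires no separation and is effective in all dimensions, including $n=3$. It is proved in Section \ref{S:hemi}.

\begin{maintheorem}\label{T:finite}
Let $Z\subset S^n$ be finite. Then $S^n\setminus Z$ is rigid in each of the following cases:
\begin{enumerate}
\item $Z$ lies in a closed hemisphere, as is always the case if $|Z|\leq n+1$;
\item $|Z|\leq e^{n/128}$.
\end{enumerate}
\end{maintheorem}

Antipodal points lie in a closed hemisphere, so part (1) contains the theorems on the twice punctured sphere in \cite{HKKZ,HLS,BBHW,WX1}. In the setting of \cite{HKKZ}, it allows any four points to be removed from $S^3$.

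\begin{corollary}\label{C:threshold}
There are universal constants $c',C'>0$ such that the following hold.
\begin{enumerate}
\item Let $Z$ be a maximal $\delta$-separated subset of $S^n$. Then $S^n\setminus Z$ is rigid if $\delta\geq C'/n$, and is not extremal if $\delta\leq c'/n$.
\item The least number $k_n$ of points whose complement fails to be rigid satisfies
\[
\max\{n+1,e^{n/128}\}<k_n\leq (C'n)^n.
\]
\end{enumerate}
\end{corollary}

This follows at once from the three theorems, since a maximal $\delta$-separated set is $\delta$-dense and has at most $(1+2/\delta)^{n+1}$ points. We have not determined $k_n$, nor the exact order of $\log k_n$.

\subsection{Spherical caps}

For geodesic balls there is a complete answer, also proved in Section \ref{S:hemi}.

\begin{maintheorem}\label{T:caps}
Let $\Omega\subset S^n$ be an open geodesic ball of radius $r\in(0,\pi]$.
\begin{enumerate}
\item If $r>\pi/2$, then $\Omega$ is rigid.
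\item If $r=\pi/2$, then $\Omega$ is extremal but not rigid.
\item If $r<\pi/2$, then $\Omega$ is not extremal.
\end{enumerate}
\end{maintheorem}

Gromov \cite[Section 3.8]{Gromov4} asked for the optimal lower bound on the Lipschitz constant of a map to the hemisphere from a manifold with $R\geq n(n-1)$. For the hemisphere and for larger caps, Xie \cite{Xie} obtained lower bounds which tend to $1$ as $n\to\infty$. Main Theorem \ref{T:caps} gives the sharp bound $1$ for smooth maps from spin manifolds in each dimension. Part (1) also answers the open question in the introduction of \cite{Xie} when the deleted set is a closed ball of radius less than $\pi/2$.

\section{Preliminaries}\label{S:prelim}

\subsection{The spinor bundle}

Let $(M,g)$ be a spin $n$-manifold and let $f:M\to S^n$. Denote by $\Sp$ the complex spinor bundle of $TM\oplus f^*TS^n$, with its connection $\nabla$ and grading operator $\gamma$. It carries anticommuting odd actions $c$ of $TM$ and $\cb$ of $f^*TS^n$, normalized so that
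\[
c(X)^*=-c(X),\quad c(X)^2=-|X|^2,\qquad \cb(Y)^*=\cb(Y),\quad \cb(Y)^2=|Y|^2.
\]
Functions and vector fields on $S^n$ are pulled back by $f$ without comment. We write $c_i=c(e_i)$ for an orthonormal frame of $TM$, and $|df|_{\tr}$ for the sum of the singular values of $df$. The following index formula goes back to Lott \cite{Lott}. For all dimensions see Cecchini-Hirsch-Zeidler \cite[Section 2.3 and the appendix]{CHZ}, where the trivial connection on $f^*TS^n$ is used. Changing the connection does not affect the index.

\begin{theorem}\label{T:index}
Let $X\subset M$ be a compact smooth domain with outer unit normal $\nu$, and suppose that $f(X)$ misses a point $o$. Let $\n$ be a unit section of $f^*TS^n$ along $\partial X$. Then
\begin{equation}\label{e:bc}
\cb(\n)c(\nu)\psi=\psi\qquad\text{on }\partial X
\end{equation}
is a self-adjoint elliptic boundary condition for the Dirac operator of $\Sp$, compatible with the grading. Up to a sign fixed by conventions, the graded index is the degree of $\n:\partial X\to S^{n-1}$, computed in a trivialization of $T(S^n\setminus\{o\})$.
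\end{theorem}

We also need the double $\Sp\oplus\Sp$, graded by $\diag(\gamma,-\gamma)$, on which $c$ and $\cb$ act diagonally. Set
\[
\cb_0=\begin{pmatrix}0&\gamma\\ \gamma&0\end{pmatrix},\qquad P=\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\]
The odd involution $\cb_0$ anticommutes with $c$ and $\cb$. Hence $\cb$ extends to $TS^n\oplus\R e_0$ by $\cb(e_0)=\cb_0$.

\subsection{Test configurations}

\begin{definition}\label{D:config}
A \emph{test configuration} consists of the following.
\begin{enumerate}
\item A connected smooth domain $U$ with $\overline U\neq S^n$, and $u\in C^\infty(\overline U)$ with $u>0$ in $U$, and with $u=0$ and $du\neq0$ on $\partial U$. We put $V=-\nabla\log u$.
\item A possibly empty smooth open set $U'\subset U$, each of whose boundary components either is a component of $\partial U$ or lies in $U$. The latter are called \emph{free}.
\item A function $\beta\geq0$ and a vector field $\xi$ on $U'$, both bounded near $\partial U$. Near the free components we require $\beta=0$ and $V+\xi=\mu e$, where $e$ is a unit field smooth up to the boundary and $\mu\to+\infty$ at the boundary.
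\end{enumerate}
Let $\n=V/|V|$ near $\partial U$, and $\n=e$ near the free components. We write $\chi'$ for the sum of the indices of a vector field on $U'$ with isolated zeros which equals $\n$ near $\partial U'$. The corresponding number for $U$ is the Euler characteristic $\chi(U)$.
\end{definition}

We consider pairs $\psi=(\psi_1,\psi_2)$ of sections of $\Sp$, with $\psi_1$ defined over $U$ and $\psi_2$ over $U'$. Outside $U'$ the second summand is absent and $\beta=0$, $P=0$. With $\V=V+\beta e_0$, define
\begin{equation}\label{e:connection}
\nabla'_X=\nabla_X+\tfrac14[\cb(df X),\cb(\V)],\qquad \Theta=\cb(\V)+\cb(\xi)P,\qquad \widehat\nabla_X=\nabla'_X-\tfrac12c(X)\Theta .
\end{equation}
The connection $\nabla'$ is unitary and compatible with $c$. The potential $\Theta$ is odd and self-adjoint, and anticommutes with $c$. Let $D=\sum c_i\nabla'_i$, and write the Lichnerowicz formula as $D^2=\nabla'^*\nabla'+\frac14R_g+\mathcal R$. The two endomorphisms that matter are
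\begin{align}
\Q&=\frac{n(n-1)}4\,(1+\Theta^2)+\mathcal R+\frac{n-1}2\sum_i c_i\,\nabla'_i\Theta,\label{e:Q}\\
\N&=\frac12\Big(n-\sum_i\cb(df\,e_i)\,c_i\Big).\notag
\end{align}
Both depend on $f$ only through its value and its differential at the given point, and $\N\geq\frac12(n-|df|_{\tr})$.

\begin{lemma}\label{L:average}
Let $w,w'$ be real diagonal $2\times2$ matrices. If $\Q\geq w\N+w'$ holds over a point of $U$ whenever $df$ is a linear isometry, then it holds there whenever $|df|\leq1$.
\end{lemma}

\begin{proof}
Choose orthonormal bases with $df\,e_i=\mu_i\bar e_i$. The term $\mathcal R$ is a sum over pairs $i\neq j$ of expressions bilinear in $df\,e_i$ and $df\,e_j$, and the other terms are affine in $df$. So $\Q-w\N-w'$ is affine in each $\mu_i$ separately. It is nonnegative at the vertices of $[-1,1]^n$, and hence on the whole cube.
\end{proof}

When $df$ is an isometry we use it to identify the tangent spaces. Then $\varepsilon=\frac12(\cb+c)$ and $\iota=\frac12(\cb-c)$ satisfy the relations of exterior and interior multiplication. The operators $\N_i=\varepsilon(e_i)\iota(e_i)$ are commuting projections with
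\[
t_i:=\cb(e_i)c_i=1-2\N_i,\qquad \N=\textstyle\sum_i\N_i .
\]
Thus $\N$ has eigenvalues $0,\dots,n$ and commutes with $\cb_0$ and $P$, while $\varepsilon$ raises its eigenvalues by one. Put
\begin{equation}\label{e:AW}
A=I+\frac{\nabla^2u}u,\qquad W=1+|V|^2+\beta^2,\qquad \zeta=\beta V-\nabla\beta,
\end{equation}
and let $\nabla^V_XY=\nabla_XY+\langle V,Y\rangle X-\langle X,Y\rangle V$, a metric connection on $TU$. For an operator $T$ we write $\re T=\frac12(T+T^*)$.

\begin{lemma}\label{L:Q}
Suppose that $df$ is an isometry at a point, and let $e_i$ be an orthonormal eigenbasis of $A$ with eigenvalues $a_i$. Then
\begin{equation}\label{e:Qformula}
\Q=q+2\re\big[\cb_0\,\varepsilon(\zeta)\N\big]+(n-1)\beta\re\big[P\,\cb(\xi)\cb_0\N\big]+\frac{n-1}2\,\Sigma P,
\end{equation}
where
\[
q=\sum_{i\neq j}\big(a_i\N_j+(W-2a_i)\N_i\N_j\big),\qquad
\Sigma=\sum_ic_i\,\cb(\nabla^V_i\xi)+n\langle V,\xi\rangle+\frac n2|\xi|^2 .
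\]
\end{lemma}

\begin{proof}
Write $(X\wedge Y)Z=\langle Y,Z\rangle X-\langle X,Z\rangle Y$. The spin lift of $X\wedge Y$ is $\frac14[\cb(X),\cb(Y)]$. So $\nabla'$ is induced by the connection $\nabla_X+X\wedge\V$ on $TS^n\oplus\R e_0$, which we also call $\nabla'$. Let
\[
\A X=X-\nabla_X\V+\langle V,X\rangle\V=AX+\langle\zeta,X\rangle e_0 .
\]
The curvature of the sphere is $X\wedge Y$, and
\[
[X\wedge\V,Y\wedge\V]=\langle V,Y\rangle X\wedge\V-\langle V,X\rangle Y\wedge\V-|\V|^2X\wedge Y.
\]
It follows that
\begin{equation}\label{e:curv}
R'(X,Y)=X\wedge\A Y+\A X\wedge Y-W\,X\wedge Y,\qquad \nabla'_X\V=WX-\A X .
\end{equation}
Since $\mathcal R=\frac12\sum_{i\neq j}c_ic_j\,\Omega_{ij}$ with $\Omega_{ij}$ the spin lift of $R'(e_i,e_j)$, we obtain
\begin{align*}
\mathcal R&=\frac14\sum_{i\neq j}\big((W-2a_i)t_it_j+2\zeta_i\,c_i\cb_0\,t_j\big),\\
\frac{n-1}2\sum_ic_i\,\cb(\nabla'_i\V)&=-\frac12\sum_{i\neq j}\big((W-a_i)t_i+\zeta_i\,c_i\cb_0\big).
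\end{align*}
Add these to $\frac{n(n-1)}4W$ and substitute $t_i=1-2\N_i$. For $\xi=0$ this gives
\[
\Q=q+\cb_0\sum_i\zeta_ic_i(\N-\N_i).
\]
Since $c_i(\N-\N_i)=\varepsilon(e_i)\N-\N\iota(e_i)$, these are the first two terms of \eqref{e:Qformula}.

The part $\Xi=\cb(\xi)P$ of the potential contributes
\[
\frac{n-1}2\sum_i c_i\nabla'_i\Xi+\frac{n(n-1)}4\big(\cb(\V)\Xi+\Xi\,\cb(\V)+\Xi^2\big),
\]
where $\nabla'_i\Xi=\cb(\nabla^V_i\xi)P+\frac\beta2[\cb(e_i)\cb_0,\Xi]$. The diagonal part of this contribution is $\frac{n-1}2\Sigma P$. Its block from the first summand to the second is
\[
\frac{n-1}4\,\beta\,P\,\cb(\xi)\Big(n-\sum_it_i\Big)\cb_0=\frac{n-1}2\,\beta\,P\,\cb(\xi)\cb_0\N,
\]
and the remaining block is the adjoint of this one.
\end{proof}

\subsection{The integral inequality}

\begin{lemma}\label{L:integral}
Let $f:M\to\Omega$ be a proper map of nonzero degree with $|df|\leq1-\eps$ for some $\eps>0$. Consider a test configuration with $\overline U\subset\Omega$ and $\chi(U)\neq\chi'$, such that $f$ is transverse to $\partial U$ and $\partial U'$. Then there are compact domains $X\subset f^{-1}(U)$ and $X'\subset f^{-1}(U')$, containing any prescribed compact subsets of these sets, and a nonzero pair $\psi=(\psi_1,\psi_2)$ defined on $X$ and $X'$, such that
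\begin{equation}\label{e:integral}
\int\Big(|\widehat\nabla\psi|^2+\langle\Q\psi,\psi\rangle+\tfrac14\big(R_g-n(n-1)\big)|\psi|^2\Big)\leq0 .
\end{equation}
If instead $U'=U$, $\beta=0$ and $\chi(U)\neq0$, the same conclusion holds with $\psi_1=0$.
\end{lemma}

\begin{proof}
For small $s>0$, remove from $U$ and $U'$ the collar $\{u<s\}$, and remove from $U'$ the open $s$-neighborhood of its free boundary. Let $X$ and $X'$ be the preimages of what remains. By transversality their boundaries are smooth, and these boundaries and the fields $\n$ on them converge smoothly as $s\to0$.

Impose \eqref{e:bc} on both summands. The operator $D+\frac n2\Theta$ differs by a bounded odd self-adjoint operator from the direct sum of the Dirac operators of $X$ and $X'$, the second with reversed grading. By Theorem \ref{T:index} its index is $\pm\deg f\cdot(\chi(U)-\chi')\neq0$. So there is a smooth $\psi\neq0$ with $D\psi=-\frac n2\Theta\psi$. In the situation of the last sentence of the lemma the summands are uncoupled, and we use the second alone.

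We now integrate by parts. This is legitimate because the summands are uncoupled near the free boundary. With $\mathcal A'=\sum_{a<n}c(\nu)c_a\nabla'_a$ for a frame tangent to the boundary, we have
\begin{align*}
\int\Big(|\nabla'\psi|^2-|D\psi|^2+\big\langle(\tfrac14R_g+\mathcal R)\psi,\psi\big\rangle\Big)&=\int_\partial\re\langle\mathcal A'\psi,\psi\rangle,\\
\int\Big(\sum_i\langle c_i(\nabla'_i\Theta)\psi,\psi\rangle+n|\Theta\psi|^2\Big)&=\int_\partial\langle c(\nu)\Theta\psi,\psi\rangle .
\end{align*}
The second identity uses $D(\Theta\psi)=\sum c_i(\nabla'_i\Theta)\psi-\Theta D\psi$. The equation for $\psi$ also gives
\[
|\nabla'\psi|^2-|D\psi|^2=|\widehat\nabla\psi|^2-\tfrac{n(n-1)}4|\Theta\psi|^2 .
\]
Adding $\frac{n-1}2$ times the second identity to the first, we find that the left side of \eqref{e:integral} equals
\begin{equation}\label{e:bdry}
\int_\partial\re\Big\langle\mathcal A'\psi+\frac{n-1}2c(\nu)\Theta\psi,\psi\Big\rangle .
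\end{equation}

Let $\mathcal A$ be defined like $\mathcal A'$ with $\nabla$ in place of $\nabla'$. Its symbol anticommutes with $\cb(\n)c(\nu)$, so the anticommutator of these two operators has order zero. Hence \eqref{e:bc} gives $|\langle\mathcal A\psi,\psi\rangle|\leq C|\psi|^2$ pointwise, with $C$ independent of $s$. Moreover $|\mathcal A'-\mathcal A|\leq\frac{n-1}2(1-\eps)|\V|$ and $\langle c(\nu)\cb(\n)\psi,\psi\rangle=-|\psi|^2$. Over $\{u=s\}$ the integrand of \eqref{e:bdry} is therefore at most
\[
\Big(C+\frac{n-1}2\big(2\beta+|\xi|-\eps|V|\big)\Big)|\psi|^2 .
\]
On the remaining boundary $V$ is bounded, and the integrand is at most $(C'-\frac{n-1}2\mu)|\psi_2|^2$. Since $|V|\to\infty$ in the first case and $\mu\to\infty$ in the second, \eqref{e:bdry} is nonpositive for small $s$.
\end{proof}

\begin{definition}
A test configuration is \emph{admissible} if $\chi(U)\neq\chi'$ and, whenever $df$ is an isometry,
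\begin{equation}\label{e:admissible}
\Q\geq w\N+P,\qquad w=\diag(w_1,w_2),
\end{equation}
where $w_1$ and $w_2$ are positive continuous functions on $U$ and $U'$ which tend to infinity at $\partial U$ and $\partial U'$ respectively.
\end{definition}

\begin{proposition}\label{P:local}
Let $(M,g,f)$ be a comparison triple over $\Omega$, and suppose that there is an admissible configuration with $\overline U\subset\Omega$. If $U_0\Subset U$ is open, nonempty and connected, then $f$ is a local isometry on some component of $f^{-1}(U_0)$.
\end{proposition}

\begin{proof}
By Sard's theorem, after an arbitrarily small rotation of the configuration we may assume that $f$ is transverse to $\partial U$ and $\partial U'$. Apply Lemma \ref{L:integral} to the metric $(1-\eps)^{-2}g$, whose scalar curvature is at least $(1-2\eps)n(n-1)$. Let the domains exhaust as $\eps\to0$, and normalize the resulting pairs $\psi^\eps$ in $L^2$. By Lemma \ref{L:average} and \eqref{e:admissible},
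\[
\int\Big(|\widehat\nabla\psi^\eps|^2+|\psi_2^\eps|^2+\tfrac12\big(n-(1-\eps)|df|_{\tr}\big)\langle w\psi^\eps,\psi^\eps\rangle\Big)\leq\frac{n^2\eps}2,
\]
where $|df|_{\tr}\leq n$ is computed with $g$. In particular $\int\langle w\psi^\eps,\psi^\eps\rangle\leq n$. As $w$ blows up at the boundary and $f$ is proper, no mass is lost in the limit.

The $\psi^\eps$ are bounded in $H^1_{\rm loc}$, so a subsequence converges in $L^2$, and weakly in $H^1_{\rm loc}$, to some $\psi$ of norm one. The limit satisfies
\[
\widehat\nabla\psi=0,\qquad\psi_2=0,\qquad(n-|df|_{\tr})\psi_1=0 .
\]
Thus $\psi_1$ is parallel for a smooth connection over $f^{-1}(U)$, and it vanishes nowhere on some component of this set. On that component all singular values of $df$ equal $1$. By properness the component covers $U$, so it contains a component of $f^{-1}(U_0)$.
\end{proof}

\section{From Local to Global Rigidity}

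Proposition \ref{P:local} says nothing about the part of $\Omega$ outside $U$. To reach it, we show that the set where $g\neq f^*g_0$ obeys the barrier principle of a minimal hypersurface.

For a symmetric $2$-tensor $S$, let $\mm(S)$ be the sum of its $n-1$ smallest eigenvalues, that is, the least eigenvalue of $(\tr S)g_0-S$. This quantity is superadditive. Following \cite{HL}, a function $G$ is \emph{strictly $(n-1)$-convex} where $\mm(\nabla^2G)>0$. Its Hessian then has at least two positive eigenvalues.

\begin{lemma}\label{L:barrier}
Let $g$ be a metric near $p\in S^n$ with $g\geq g_0$ and $R_g\geq n(n-1)$, and let $G$ be strictly $(n-1)$-convex near $p$. If $g=g_0$ on $\{G>G(p)\}$, then $g=g_0$ in a neighborhood of $p$.
\end{lemma}

\begin{proof}
Let $h=g-g_0\geq0$ and work in a small closed ball about $p$. A nonnegative smooth function $k$ satisfies $|\nabla k|^2\leq Ck$ locally, by Taylor's theorem. Applying this to $h(X,X)$ for coordinate fields $X$ and their pairwise sums gives $|\nabla h|^2\leq C\tr h$. With constants depending on the $C^2$ norm of $h$, we have
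\[
R_g-n(n-1)=\dv\dv h-\Delta\tr h+O(|h|+|\nabla h|^2).
\]
Consequently
\begin{equation}\label{e:lin}
\dv\dv h-\Delta\tr h\geq-C\tr h .
\end{equation}

Replace $G$ by $G-G(p)-\eps|x-p|^2$ with $\eps$ small. Then $\mm(\nabla^2G)\geq c_0>0$ on the ball, and $G\leq-\eps|x-p|^2$ on $\supp h$. For small $\eta>0$ let $\varphi=(G+\eta)_+^3$. The set $\supp\varphi\cap\supp h$ stays away from the boundary of the ball, and $\varphi\leq\eta(G+\eta)_+^2$ on $\supp h$. Also $(\Delta\varphi)g_0-\nabla^2\varphi\geq3c_0(G+\eta)_+^2g_0$. Testing \eqref{e:lin} against $\varphi$ yields
\[
3c_0\int(G+\eta)_+^2\tr h\leq\int\big\langle h,(\Delta\varphi)g_0-\nabla^2\varphi\big\rangle\leq C\eta\int(G+\eta)_+^2\tr h .
\]
If $C\eta<3c_0$, then $h$ vanishes on the neighborhood $\{G>-\eta\}$ of $p$.
\end{proof}

\begin{lemma}\label{L:sweep}
Let $(M,g,f)$ be a comparison triple over a simply connected domain $\Omega$. Let $G$ be a Morse function on $\Omega$ which does not attain its infimum, and such that $\{G\geq t\}$ is compact for all $t>\inf G$. Suppose that for some $a>\inf G$, the function $G$ is strictly $(n-1)$-convex on $\{G\leq a\}$ and $f$ is a local isometry on a component $M_a$ of $\{G\circ f>a\}$. Then $f$ is an isometry.
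\end{lemma}

\begin{proof}
For $t\in(\inf G,a]$ let $M_t$ be the component of $\{G\circ f>t\}$ containing $M_a$. Let $t_*$ be the infimum of those $t$ for which $f$ is a local isometry on $M_t$, and suppose that $t_*>\inf G$. Then $f$ is a local isometry on $M_{t_*}$.

At $p\in\partial M_{t_*}$ the differential $df_p$ is an isometry, so $f$ is a diffeomorphism near $p$. Take a small ball $B$ about $p$ in a chart where $G\circ f$ is linear or in Morse normal form. Since the Hessian has at least two positive eigenvalues, $B\cap\{G\circ f>t_*\}$ is connected and is dense in $B\cap\{G\circ f\geq t_*\}$. In particular it lies in $M_{t_*}$, and Lemma \ref{L:barrier} shows that $f$ is a local isometry near $p$.

The same observation shows that the compact set $\overline{M_{t_*}}$ is relatively open in $\{G\circ f\geq t_*\}$. It therefore has a compact neighborhood on which $f$ is a local isometry and on whose boundary $G\circ f<t_*$. This neighborhood contains $M_t$ for some $t<t_*$, a contradiction.

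So $t_*=\inf G$. The sets $M_t$ exhaust the connected manifold $M$, and $f$ is a proper local isometry. It is thus a covering of $\Omega$, and hence an isometry.
\end{proof}

\begin{proposition}\label{P:punctures}
Let $Z\subset S^n$ be finite. Suppose that $\varphi\in C^\infty(S^n)$ is negative on $Z$ and strictly $(n-1)$-convex on $\{\varphi\leq0\}$. If there is an admissible configuration such that $\overline U\cap Z=\emptyset$ and $U$ contains a component of $\{\varphi>0\}$, then $S^n\setminus Z$ is rigid.
\end{proposition}

\begin{proof}
For $z\in S^n$ the function $\ell_z=1-x\cdot z$ satisfies
\begin{equation}\label{e:ell}
\nabla^2\ell_z=(1-\ell_z)g_0,\qquad|\nabla\ell_z|^2=\ell_z(2-\ell_z).
\end{equation}
Hence $\mm(\nabla^2\log\ell_z)=(n-3)/\ell_z-(n-2)\geq-(n-2)$.

Choose $a>0$ so small that $\varphi$ is strictly $(n-1)$-convex on $\{\varphi\leq4a\}$ and exceeds $4a$ somewhere on the given component. For small $\eta>0$, the function
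\[
G_0=\varphi+\eta\sum_{z\in Z}\log(\ell_z/2)\leq\varphi
\]
tends to $-\infty$ at $Z$. It satisfies $\{G_0\leq3a\}\subset\{\varphi\leq4a\}$ and is strictly $(n-1)$-convex on this set. Approximate $G_0$ on $S^n\setminus Z$ by a Morse function $G$ in the strong $C^2$ topology. Then $G$ is strictly $(n-1)$-convex on $\{G\leq2a\}$, and $\{G>2a\}$ has a component $U_0\Subset U$. Now apply Proposition \ref{P:local} and Lemma \ref{L:sweep}, noting that $S^n\setminus Z$ is simply connected.
\end{proof}

\section{Hemispheres and Small Sets of Punctures}\label{S:hemi}

In this section a single summand suffices. For a function $u$ on the sphere we write $B[u]=\nabla^2u+ug_0$, so that $A=B[u]/u$. The operator $B$ annihilates linear functions.

\begin{lemma}\label{L:one}
Let $u\in C^\infty(S^n)$ be negative somewhere, and let $U$ be a component of $\{u>0\}$. Suppose that on $\overline U$
\begin{equation}\label{e:one}
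\mm(B[u])>0,\qquad 2u\,B[u]<(u^2+|\nabla u|^2)\,g_0 .
\end{equation}
Then $U$ and $u$, with $U'=\emptyset$, form an admissible configuration.
\end{lemma}

\begin{proof}
The second inequality shows that $du\neq0$ on $\partial U$, and that $\nabla^2u<0$ at each critical point in $U$. By the Poincar\'e-Hopf theorem $\chi(U)$ is the number of these points, so $\chi(U)>0=\chi'$. The same inequality says that $W-2a_i>0$. Lemma \ref{L:Q} then gives $\Q=q\geq u^{-1}\mm(B[u])\,\N$.
\end{proof}

\subsection{Proof of Main Theorem \ref{T:finite}}

It suffices to find $u\in C^\infty(S^n)$ which is negative on $Z$ and satisfies \eqref{e:one} on all of $S^n$. Indeed, $n\int u=\int\tr B[u]>0$, so $u$ is positive somewhere. Moreover $\nabla^2u\geq B[u]$ on $\{u\leq0\}$. Thus Lemma \ref{L:one} and Proposition \ref{P:punctures} apply with $\varphi=u$.

\smallskip
(1) Assume that $Z\subset\{x_0\leq0\}$. For $\eta,\tau\in(0,1)$ let $s_z=\ell_z+\tau\in(0,3]$, and set
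\[
v=\frac12+\sum_{z\in Z}(s_z^\eta-1).
\]
By \eqref{e:ell} and $n\geq3$,
\[
\mm(\nabla^2s_z^\eta)=\eta s_z^{\eta-1}\Big((n-1)(1-\ell_z)-(1-\eta)\frac{\ell_z(2-\ell_z)}{s_z}\Big)\geq2\eta^2s_z^{\eta-1}-(n-1)\eta s_z^\eta .
\]
Therefore
\[
\mm(B[v])\geq\frac{n-1}2+\sum_{z\in Z}\Big(2\eta^2s_z^{\eta-1}+(n-1)\big((1-\eta)s_z^\eta-1\big)\Big).
\]
Let $\eta\to0$. Where $s_z\leq\eta^3$, the first term in the bracket is at least $2\eta^{3\eta-1}\to\infty$. Where $s_z\geq\eta^3$, the second term tends to zero uniformly. So we may fix $\eta$ such that $\mm(B[v])>0$ for every $\tau$, and such that $|Z|(3^\eta-1)<\frac14$. Choosing $\tau$ with $\tau^\eta<\frac14$ makes $v<0$ on $Z$.

Now take $u=x_0+\eps v$. This function is negative on $Z$ and has $B[u]=\eps B[v]$. As $\eps\to0$ we have $u^2+|\nabla u|^2\to1$ uniformly, so \eqref{e:one} holds for small $\eps$.

Finally, any $n$ points lie on an equator, so any $n+1$ points lie in a closed hemisphere.

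\smallskip
(2) A cap $\{x\cdot z\geq\frac18\}$ has normalized measure at most $e^{-(n+1)/128}$, see \cite[Lemma 2.2]{Ball}. After a rotation we may therefore assume that $x_0<\frac18$ on $Z$. Let $\lambda=n/8$, and define on $\R^{n+1}$
\[
p(x)=\frac1\lambda\log\sum_{z\in Z}e^{\lambda x\cdot z},\qquad u=x_0+\frac18-\frac p4 .
\]
Since $p\geq1$ on $Z$, we have $u<0$ there.

Consider the probability measure on $Z$ with weights proportional to $e^{\lambda x\cdot z}$. The Euclidean gradient $Dp$ is its mean, $D^2p$ is $\lambda$ times its covariance, and $\lambda(p-x\cdot Dp)$ is its entropy. Thus
\[
|Dp|\leq1,\qquad D^2p\geq0,\qquad\tr D^2p\leq\lambda,\qquad0\leq p-x\cdot Dp\leq\lambda^{-1}\log|Z|\leq\tfrac1{16}.
\]
Let $b=u-x\cdot Du$, so that $\frac7{64}\leq b\leq\frac18$. On the sphere $B[u]=b\,g_0-\frac14D^2p|_{TS^n}$. Hence $B[u]\leq\frac18g_0$ and
\[
\mm(B[u])\geq\frac7{64}(n-1)-\frac n{32}>0 .
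\]
Furthermore $\varrho:=(u^2+|\nabla u|^2)^{1/2}=|Du+bx|\geq\frac58$. Where $u\geq0$ we get $2uB[u]\leq\frac14\varrho\,g_0<\varrho^2g_0$. Where $u<0$, we do not need the second inequality of \eqref{e:one}, because Lemma \ref{L:one} uses it only on $\overline U$. The reduction at the start of the proof therefore applies. \qed

\subsection{Proof of Main Theorem \ref{T:caps}}

(1) Write $\Omega=\{x_0>-a\}$ with $0<a\leq1$, and let $u=x_0+\frac a2$. Then $B[u]=\frac a2g_0$ and $u^2+|\nabla u|^2=au+1-\frac{a^2}4$, so \eqref{e:one} holds. By Proposition \ref{P:local}, any comparison map is a local isometry on a component of $\{x_0\circ f>-\frac a4\}$. Since $\nabla^2x_0=-x_0g_0$ is positive definite where $x_0<0$, Lemma \ref{L:sweep} applies with $G=x_0$.

\smallskip
(2) Let $(M,g,f)$ be a comparison triple over $\Omega=\{x_0>0\}$, and let $t\in(0,\frac14)$ be a regular value of $x_0\circ f$. Use the second summand alone, with
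\[
U=U'=\{x_0>t\},\qquad u=x_0-t,\qquad\beta=0,\qquad\xi=-4nt\,\nabla x_0=4nt\,uV .
\]
Here all $a_i$ equal $-t/u$, so $q\geq-n(n-1)t/u$. Because $\xi$ is parallel to $V$, we have
\[
\nabla^V_X\xi=4nt\,x_0X+\langle V,\xi\rangle X^\perp,
\]
where $X^\perp$ is the component of $X$ orthogonal to $V$. It follows that
\[
\Sigma\geq\langle V,\xi\rangle-4n^2t=4nt\Big(\frac{1-x_0^2}u-n\Big).
\]
By Lemmas \ref{L:Q} and \ref{L:average}, whenever $|df|\leq1$ we have
\[
\Q\geq n(n-1)t\Big(\frac{1-2x_0^2}u-2n\Big)\geq t\Big(\frac1{x_0}-C_n\Big),
\]
with $C_n$ depending only on $n$. Lemma \ref{L:integral} for the metric $(1-t)^{-2}g$ now gives sections $\psi^t$ of unit $L^2$ norm, on domains exhausting $M$ as $t\to0$, such that
\[
\int\Big(|\widehat\nabla\psi^t|^2+\frac18\big(R_g-n(n-1)\big)|\psi^t|^2+\frac t{x_0}|\psi^t|^2\Big)\leq C_n't .
\]
The last term on the left prevents loss of mass. As in Proposition \ref{P:local}, a subsequence converges to a nonzero section $\psi$ on $M$ which is parallel for the limiting connection and satisfies $(R_g-n(n-1))\psi=0$. Since $M$ is connected, $R_g\equiv n(n-1)$.

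To see that rigidity fails, write $(x_0,x_1)=s(\sin\theta,\cos\theta)$ with $s>0$ and $\theta\in(0,\pi)$. The metric $g_0+3s^2d\theta^2$ is the pullback of $g_0$ under the local diffeomorphism $\theta\mapsto2\theta$. It has constant curvature $1$ and dominates $g_0$.

\smallskip
(3) Let $\theta\in[0,r)$ be the distance from the center and let $k=\pi/(2r)$. The smooth metric
\[
g=\sin^2r\,\big(k^2d\theta^2+\sin^2(k\theta)\,g_{S^{n-1}}\big)
\]
has $R_g=n(n-1)/\sin^2r>n(n-1)$. We have $k\sin r\geq1$, and $\sin(k\theta)/\sin\theta$ decreases on $(0,r]$ to the value $1/\sin r$. Hence $g\geq g_0$. \qed

\section{Separated Punctures}\label{S:separated}

This section contains the proof of Main Theorem \ref{T:separated}. Each hole cut out of $U$ changes $\chi(U)$ by $\pm1$. We compensate with an annular component of $U'$ around the hole, and use the coupling $\beta$ to restore the positivity of $\Q$.

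Let $K$ be a large universal constant, put $\delta=K/n$, and assume that the points of $Z$ have mutual distances at least $K\delta=K^2/n$. By Main Theorem \ref{T:finite} we may suppose that $|Z|\geq2$. Then $n\geq K^2/2$ and $\delta\leq2/K$.

\subsection{The background configuration}

Fix $o\in Z$, and on $S^n\setminus\{o\}$ define
\[
u_0=1-x\cdot o,\qquad\sigma=u_0^{-1/2}=\frac{\sqrt2}{|x-o|}\geq\frac1{\sqrt2},\qquad V_0=-\nabla\log u_0 .
\]
For $u=u_0$ and $\beta=0$ we have $A=\sigma^2I$ and $W=1+|V_0|^2=2\sigma^2$. Therefore $q=(n-1)\sigma^2\N$. By \eqref{e:curv}, the connection $\nabla^{V_0}$ is flat and $\nabla^{V_0}_XV_0=\sigma^2X$. In a parallel frame, $V_0$ is thus a local isometry from the complete flat metric $\sigma^4g_0$ to $\R^n$ which vanishes at $-o$. In other words, it is stereographic projection from $o$.

Fix $z\in Z\setminus\{o\}$ and write $\sigma_z=\sigma(z)$. Let $\overline V$ be the $\nabla^{V_0}$-parallel field which equals $V_0$ at $z$, and let $\xi_z=\overline V-V_0$. The distance formula for stereographic projection and the identity $1+|\overline V|^2=2\sigma_z^2$ give
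\begin{equation}\label{e:xi}
|\xi_z|=\sigma\sigma_z|x-z|,\qquad\nabla_X^{V_0}\xi_z=-\sigma^2X,\qquad\langle V_0,\xi_z\rangle+\tfrac12|\xi_z|^2=\sigma_z^2-\sigma^2 .
\end{equation}
Define
\[
\rho=\frac{|\xi_z|^2}{\delta^2\sigma_z^4}=\frac{|x-z|^2\,|z-o|^2}{\delta^2\,|x-o|^2},\qquad m=\frac{\sigma^2}{\delta\sigma_z^2}.
\]
These satisfy $\nabla\rho=-2m^2\sigma^{-2}\xi_z$, $|\nabla\rho|^2=4\rho m^2$ and $\nabla m=mV_0$.

The sublevel sets of $\rho$ are round balls containing $z$. On $\{\rho\leq2\}$ we have $|x-z|\leq\sqrt2K^{-1}|x-o|$. For large $K$ it follows that on this ball
\begin{equation}\label{e:small}
\frac34\leq\frac{\sigma^2}{\sigma_z^2}\leq\frac43,\qquad|x-z|\leq2\delta,\qquad m\leq\frac2\delta,\qquad|\xi_z|\leq\frac{3\sigma}K,\qquad|\langle V_0,\xi_z\rangle|\leq\frac{\sigma^2}2 .
\end{equation}
In particular the balls $\{\rho\leq2\}$ for different $z$ are disjoint from each other and from $\{|x-o|\leq2\delta\}$.

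\subsection{The construction}

Choose a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ on $[0,\frac34]$, $\vartheta=0$ on $[1,\infty)$ and $|\vartheta'|\leq5$. Set
\[
\omega(\rho)=\delta\tan\Big(\vartheta(\rho)\arctan\frac4\delta\Big),\qquad\phi(\rho)=1-\frac18\int_\rho^\infty\omega^2 .
\]
Then $\omega$ decreases from $4$ to $0$ on $[\frac34,1]$, and
\begin{equation}\label{e:omega}
|\omega'|\leq8(\delta+\omega^2/\delta).
\end{equation}
The function $\phi$ is concave, equals $1$ for $\rho\geq1$, and is at least $\frac12$ for $\rho\geq\frac34$. It has slope $2$ for $\rho\leq\frac34$, so it has a simple zero $\rho_0\in[\frac14,\frac12]$.

Write $\overline V=\tan\theta_0\cdot e$, where $e$ is a $\nabla^{V_0}$-parallel unit field and $\theta_0\in[0,\frac\pi2)$. Choose a smooth function $\theta$ on $[0,2]$ with $0\leq\theta'\leq2$, which equals $\theta_0$ on $[0,1]$ and first reaches $\frac\pi2$ at $2$. On the annulus $\{\rho_0<\rho<2\}$ define
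\[
u=u_0\,\phi(\rho),\qquad\beta=m\,\omega(\rho),\qquad\xi=\tan\theta(\rho)\,e-V_0 .
\]
Do this for every $z\in Z\setminus\{o\}$, and let $U'$ be the union of the annuli. Its free boundary consists of the spheres $\{\rho=2\}$.

Outside the balls $\{\rho<2\}$ let $u=u_0-\eta\chi_o$. Here $\chi_o$ is a cutoff function supported in $\{|x-o|<\delta\}$ and equal to $1$ on $\{|x-o|\leq\delta/2\}$, and $\eta>0$ is small. Let $U$ be the complement of the closed balls $\{u_0\leq\eta\}$ and $\{\rho\leq\rho_0\}$. These data form a test configuration with $\overline U\cap Z=\emptyset$.

With $k=|Z|-1$ we have $\chi(U)=1-k(-1)^n$. On the inner sphere of an annulus, $\n$ points into the hole, and so extends over the hole with total index $(-1)^n$. On the outer sphere, $\n=e$ extends over the whole ball without zeros. Hence $\chi'=-k(-1)^n$, and
\[
\chi(U)-\chi'=1 .
\]

\subsection{Verification of admissibility}

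We check \eqref{e:admissible} in three regions, assuming that $df$ is an isometry.

\smallskip
\emph{Step 1: the first summand away from the balls $\{\rho\leq1\}$.} Here $\beta=0$ and $\Q=q$. Where $\chi_o=0$ we have $q=(n-1)\sigma^2\N$. Where $\chi_o=1$ we have
\[
B[u]=(1-\eta)g_0,\qquad u^2+|\nabla u|^2=2(1-\eta)u+\eta(2-\eta).
\]
So $W\geq2a_i$ and $q\geq(n-1)(1-\eta)u^{-1}\N$ there. In the remaining region $a_i=\sigma^2+O(\eta)$ and $W-2a_i=O(\eta)$, so $q\geq\sigma^2\N$ once $\eta$ is small.

\smallskip
\emph{Step 2: the second summand on $\{1\leq\rho<2\}$.} Here the connection is flat, and $\Theta=\mu\,\cb(e)$ with $\mu=\tan\theta(\rho)$ and $e$ parallel. Also $|\nabla\theta|\leq4\sqrt2\,m\leq12n/K$. Directly from \eqref{e:Q}, for large $K$,
\[
\Q\geq\frac{n-1}4(1+\mu^2)\big(n-2|\nabla\theta|\big)\geq(1+\mu^2)\N+1 .
\]

\smallskip
\emph{Step 3: both summands on $\{\rho_0<\rho\leq1\}$.} Here $\xi=\xi_z$. Put $\kappa=2m^2\phi'/\phi\geq0$, so that
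\[
V=V_0+Y,\qquad Y=\kappa\sigma^{-2}\xi,\qquad|Y|^2=\rho\kappa^2/m^2,\qquad\beta^2=4\phi\kappa\leq4\kappa .
\]
The chain rule gives
\[
B[u_0\phi(\rho)]=(\phi-\rho\phi')B[u_0]+\phi'B[u_0\rho]+u_0\phi''d\rho\otimes d\rho .
\]
Moreover $B[u_0]=g_0$, and $u_0\rho=2(\delta\sigma_z)^{-2}(1-x\cdot z)$ gives $B[u_0\rho]=2(\delta\sigma_z)^{-2}g_0$. Using \eqref{e:xi}, we obtain
\[
A=bI-E,\qquad b=\sigma^2+\kappa+\langle V_0,Y\rangle,\qquad E=-\frac{\phi''}\phi\,d\rho\otimes d\rho\geq0 .
\]
By \eqref{e:small} we have $b\geq\sigma^2+\kappa/2$. Since $W=2\sigma^2+2\langle V_0,Y\rangle+|Y|^2+\beta^2$,
\begin{equation}\label{e:W}
W-2b=|Y|^2+\beta^2-2\kappa\geq\tfrac12|Y|^2 .
\end{equation}
To see the inequality, let $y=\kappa/m^2$. It then reads $\frac12\rho y^2+\omega^2\geq2y$. For $\rho\geq\frac34$ it holds because $y=\omega^2/(4\phi)\leq\omega^2/2$. For $\frac14\leq\rho\leq\frac34$ it holds because $\omega=4$ and $y^2/8+16\geq2y$.

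We now estimate the four terms of \eqref{e:Qformula}. The tensor $E$ is supported where $\phi\geq\frac12$, so $\tr E\leq8m^2|\omega'|$. Together with \eqref{e:W}, this gives
\begin{equation}\label{e:t1}
q\geq\Big((n-1)\big(\sigma^2+\tfrac\kappa2\big)-8m^2|\omega'|\Big)\N+\tfrac12|Y|^2\N(\N-1).
\end{equation}

Next, $\zeta=\beta Y-m\omega'\nabla\rho$, so $|\zeta|\leq\beta|Y|+2m^2|\omega'|$. If $\alpha_j$ is the norm of the component of $\psi$ on which $\N=j$, then
\[
2\,|\langle\cb_0\varepsilon(\zeta)\N\psi,\psi\rangle|\leq2|\zeta|\sum_{j\geq1}j\,\alpha_j\alpha_{j+1}.
\]
We use $2\beta|Y|\,j\alpha_j\alpha_{j+1}\leq\frac12|Y|^2j(j+1)\alpha_{j+1}^2+2\beta^2j\alpha_j^2$ for the first part of $\zeta$, and $2\alpha_j\alpha_{j+1}\leq\alpha_j^2+\alpha_{j+1}^2$ for the second. The result is
\begin{equation}\label{e:t2}
2\re\big[\cb_0\varepsilon(\zeta)\N\big]\geq-\tfrac12|Y|^2\N(\N-1)-\big(8\kappa+4m^2|\omega'|\big)\N .
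\end{equation}

For the third term,
\[
(n-1)\beta|\xi|\,|\N\psi|\,|P\psi|\leq\frac{n(n-1)}8\sigma^2|P\psi|^2+2\beta^2\frac{|\xi|^2}{\sigma^2}|\N\psi|^2 .
\]
With $\N^2\leq n\N$ and \eqref{e:small}, this yields
\begin{equation}\label{e:t3}
(n-1)\beta\re\big[P\cb(\xi)\cb_0\N\big]\geq-\frac{n(n-1)}8\sigma^2P-\frac{72}{K^2}\,n\kappa\N .
\end{equation}

Finally, $Y$ is a nonnegative multiple of $\xi$. Hence $\nabla^V_X\xi=-\sigma^2X+\langle Y,\xi\rangle X^\perp$, where $X^\perp$ is the component orthogonal to $\xi$. By \eqref{e:xi} and \eqref{e:small},
\begin{equation}\label{e:t4}
\Sigma\geq\sigma^2(n-2\N)+\langle Y,\xi\rangle+n(\sigma_z^2-\sigma^2)\geq\sigma^2\big(\tfrac34n-2\N\big).
\end{equation}

Combining \eqref{e:t1}--\eqref{e:t4}, we find
\[
\Q\geq(n-1)\Big(\frac\kappa2\N+\sigma^2\N+\sigma^2\big(\tfrac n4-\N\big)P\Big)-\Big(12m^2|\omega'|+8\kappa+\frac{72}{K^2}n\kappa\Big)\N .
\]
Because $\N\leq n$, we have $\N+(\frac n4-\N)P\geq\frac18(\N+nP)$. By \eqref{e:omega} and \eqref{e:small},
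\[
m^2|\omega'|\leq8\Big(m^2\delta+\frac{\beta^2}\delta\Big)\leq\frac{64}\delta(\sigma^2+\kappa)=\frac{64}K\,n(\sigma^2+\kappa).
\]
This is where the scale $1/n$ enters. Also $8\kappa\leq16K^{-2}n\kappa$. For a large universal $K$ we conclude that
\[
\Q\geq\frac n{10}(\sigma^2+\kappa)\N+P .
\]

\smallskip
The coefficients of $\N$ found in the three steps are locally bounded away from zero. They tend to infinity at the relevant boundaries, since $u^{-1}\to\infty$ at the hole around $o$, $\mu\to\infty$ as $\rho\to2$, and $\kappa\to\infty$ as $\rho\to\rho_0$. The configuration is therefore admissible.

To finish, let $\varphi\in C^\infty(S^n)$ equal $|x-z|^2-9\delta^2$ on $\{|x-z|\leq4\delta\}$ for each $z\in Z$, and be positive elsewhere. It is strictly convex on $\{\varphi\leq0\}$, and $\{\varphi>0\}\subset U$. By Proposition \ref{P:punctures}, $S^n\setminus Z$ is rigid. This proves Main Theorem \ref{T:separated} with $C=K^2$. \qed

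\section{The Counterexamples}\label{S:counter}

We now prove Main Theorem \ref{T:counter}. Producing positive scalar curvature on a manifold with boundary from a superharmonic conformal factor is a classical device; compare the negative mass examples on tori in \cite[Section 8]{LM}. What we need in addition is control of the Lipschitz constant of the map that closes the holes.

All constants in this section are universal. We may assume that $\delta$ is smaller than any given constant $\delta_0$, since otherwise $g=g_0$ works with $c\leq6\delta_0^2$. Replacing $Z$ by a maximal $\delta$-separated subset, we may also assume that $Z$ is finite, $\delta$-separated and $2\delta$-dense.

\subsection{A family of probability measures}

Let $\Lambda=400n/\delta^2$ and $\tau_z(x)=|x-z|/\delta$, and set
\[
F=\sum_{z\in Z}e^{\Lambda(x\cdot z-1)}=\sum_{z\in Z}e^{-200n\tau_z^2},\qquad\pi_z=F^{-1}e^{-200n\tau_z^2}.
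\]
We write $\mathbb E$ and $\Var$ for the mean and total variance with respect to the weights $\pi_z(x)$.

By comparing volumes in $\R^{n+1}$, at most $(2j+3)^{n+1}$ points of $Z$ have $\tau_z<j+1$. Therefore
\[
\sum_ze^{-4n\tau_z^2}\leq\sum_{j\geq0}(2j+3)^{n+1}e^{-4nj^2}\leq e^{2n}.
\]
Since some $\tau_z$ is at most $2$, we get $e^{-800n}\leq F\leq e^{2n}$ and $\mathbb E\,e^{100n\tau^2}\leq e^{802n}$. Jensen's inequality then gives $\mathbb E\,e^{\tau^2}\leq e^9$, and
\begin{equation}\label{e:moments}
\mathbb E\,\tau^2\leq9,\qquad\mathbb E\,\tau^4\leq2e^9,\qquad-\mathbb E\log\pi\leq\log\sum_ze^{-4n\tau_z^2}+4n\,\mathbb E\,\tau^2\leq38n .
\end{equation}

\subsection{Curvature on the walls}

Let $\Omega_0=\{\max_z\pi_z<\frac34\}$. Denote by $z^\top=z-(x\cdot z)x$ the tangential part of $z$ at $x$, and note that $|z^\top|\leq\delta\tau_z$. We have
\[
\nabla\log F=\Lambda\,\mathbb E\,z^\top,\qquad\Delta\log F=\Lambda^2\Var(z^\top)-n\Lambda\,\mathbb E(x\cdot z).
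\]
On $\Omega_0$,
\[
\Var(z)=\frac12\sum_{z,z'}\pi_z\pi_{z'}|z-z'|^2\geq\frac{\delta^2}8,\qquad\Var(x\cdot z)\leq\frac{\delta^4}4\,\mathbb E\,\tau^4 .
\]
Now $\Var(z^\top)=\Var(z)-\Var(x\cdot z)$ and $n\Lambda=\Lambda^2\delta^2/400$. So for small $\delta$ we have on $\Omega_0$
\[
\Delta\log F\geq\frac{\Lambda^2\delta^2}{10},\qquad|\nabla\log F|^2\leq9\Lambda^2\delta^2 .
\]
Hence $v=F^{-1/180}$ satisfies $-\Delta v\geq\frac1{3600}\Lambda^2\delta^2v$ there. By the bounds on $F$, the factor $v^{4/(n-2)}$ lies between two positive universal constants. The metric $g_1=v^{4/(n-2)}g_0$ has
\[
R_{g_1}=v^{-4/(n-2)}\Big(n(n-1)-\frac{4(n-1)}{n-2}\frac{\Delta v}v\Big),
\]
and so on $\Omega_0$
\begin{equation}\label{e:g1}
g_1\geq c_1g_0,\qquad R_{g_1}\geq c_1n^2\delta^{-2}.
\end{equation}

\subsection{Closing the holes}

Fix $z\in Z$ and let $\theta$ be the geodesic distance from $z$. Consider the smooth vector field $X=(x\cdot z)x-z=\sin\theta\,\partial_\theta$. At points with $\theta\leq\frac\pi2$ and $\pi_z\leq\frac34$, \eqref{e:moments} gives
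\begin{align*}
-X(\log\pi_z)&=\sum_{z'}\pi_{z'}\Big(\cos\theta\,\log\frac{\pi_{z'}}{\pi_z}+\Lambda(1-z\cdot z')\Big)\\
&\geq-38n+(1-\pi_z)\frac{\Lambda\delta^2}2\geq12n .
\end{align*}
Since $X$ vanishes at $z$, this forces $\pi_z(z)>\frac34$. It also shows that along each geodesic from $z$, once $\pi_z$ reaches $\frac34$ it has negative derivative up to $\theta=\frac\pi2$.

The sets $U_z=\{\pi_z>\frac12\}$ are disjoint. At points of $U_z$ the nearest point of $Z$ is $z$, so $U_z\subset\{|x-z|\leq2\delta\}$. It follows that each geodesic ray from $z$ meets $U_z$ in an interval $[0,\theta_2)$. It meets $U_z\cap\Omega_0$ in an interval $(\theta_1,\theta_2)$ with $\theta_1>0$, on which $\pi_z$ decreases from $\frac34$ to $\frac12$.

Fix a smooth nonincreasing function $\alpha:[0,\frac34]\to[0,1]$ which equals $1$ on $[0,\frac35]$ and vanishes only at $\frac34$. Define $T$ on $\Omega_0$ to be the identity outside $\bigcup_zU_z$, and put
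\[
T(x)=\exp_z\big(\alpha(\pi_z(x))\exp_z^{-1}x\big),\qquad x\in U_z\cap\Omega_0 .
\]
On each ray, $\theta\mapsto\alpha(\pi_z)\theta$ has positive derivative and maps $(\theta_1,\theta_2)$ onto $(0,\theta_2)$. Thus $T:\Omega_0\to S^n\setminus Z$ is a diffeomorphism.

On $U_z$ we have $\theta\leq3\delta$ and $|\nabla\pi_z|\leq\Lambda(2\delta+3\delta)$. A radial contraction of a hemisphere by a constant factor is $1$-Lipschitz. Therefore
\[
|dT|\leq1+15\Lambda\delta^2\sup|\alpha'|\leq C_1n .
\]
Finally, set
\[
g=\frac{C_1^2n^2}{c_1}\,(T^{-1})^*g_1\qquad\text{on }S^n\setminus Z .
\]
By \eqref{e:g1} we have $T^*g\geq C_1^2n^2g_0\geq T^*g_0$, so $g\geq g_0$. Moreover $R_g\geq c_1^2C_1^{-2}\delta^{-2}$. This completes the proof. \qed

\end{document}
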